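\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\one}{\mathbf 1}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sI}{\mathsf I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\Ver}{\mathrm{Ver}}
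\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\FP}{FPdim}

\title{$p$-Jones-Wenzl idempotents and prime varieties of algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any field of characteristic $p$ we classify the multilinear identities of prime varieties of associative algebras, as Kemer did in characteristic zero. They are the identities of the matrix algebras $X\ot X^*$ and, for odd $p$, of their products with a Clifford algebra. Here $X$ is an object of one of the categories $\Ver_{p^n}$ built from the $p$-Jones-Wenzl idempotents. The identities determine the algebra up to extension of scalars. We deduce this from an embedding theorem for symmetric monoidal categories which need not be abelian or have duals.
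\end{abstract}
\maketitle

\section{Introduction}

\subsection{How special is $SL_2$?}
Burrull, Libedinsky and Sentinelli \cite{BLS} constructed the idempotents ${}^p\mathrm{JW}_i$ that cut out the indecomposable objects of the Temperley-Lieb category in characteristic $p$. Those with $i=p^n-1$ generate an infinite chain of tensor ideals, which has no counterpart in characteristic zero. The quotients have abelian envelopes $\Ver_{p^n}$ \cite{BEO,C1}.

One can read these ideals as exotic ways of doing multilinear algebra in dimension two. It is natural to ask what the exotic ways are in higher dimension, and whether they require anything beyond $SL_2$. In ring theory this question is much older than the idempotents.

\subsection{Prime varieties}
The building blocks of the theory of polynomial identities are the prime varieties of associative algebras. In characteristic zero Kemer \cite{K1} proved that the proper ones are generated by the matrix algebras and by the Grassmann envelopes of the other simple superalgebras.

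In characteristic $p$ this list is incomplete, as Razmyslov discovered (see \cite{Ra}), and finding the right one is a long-standing problem. Kemer studied it for multilinear identities \cite{K2,K3}, and solved it for the subvarieties of the variety of $2\times2$ matrices \cite{K4}.

Our main result, Theorem \ref{main}, solves the multilinear problem in general. Kemer's list becomes correct in every characteristic $p$ once super vector spaces are replaced by the objects of the categories $\Ver_{p^n}$. So every exotic prime system of multilinear identities, for matrices of any size, comes from the $p$-Jones-Wenzl idempotents.

\subsection{The method and earlier work}
A prime variety gives a symmetric monoidal category without zero divisors. It has neither kernels nor duals. In Section \ref{rank} we use Cramer's rule to show that it acquires both at its generic point. Sections \ref{frob} and \ref{tameness} map the resulting abelian category to $\Ver_{p^n}$. Together these steps give Theorem \ref{embed}. Section \ref{simple} identifies the algebras that occur.

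Dividing by torsion is an idea of O'Sullivan \cite{OS}, who proved an analogue of Theorem \ref{embed} for rigid categories in characteristic zero. Expanding a vanishing antisymmetrizer is a classical device of Razmyslov \cite{Ra}.

The abelian step is the finitely generated case of \cite[Conjecture 1.4]{BEO}. The literature covers Frobenius exact categories \cite{CEO1} and finite categories \cite{OAI,CF2}. Our categories need not be of either kind, so we prove what is required, using \cite{CEO1}. The functors $\Phi_E$ below are those of Coulembier and Flake \cite{CF1}. We claim no novelty for their monoidality or for their exactness on $\Ver_{p^m}$ (compare \cite{OAI,CF2}), and include proofs because we need finer statements. Iterating a Frobenius functor goes back to \cite{Os,CEO1}.

\subsection{Perspectives}
The following questions are not settled here.
\begin{enumerate}
\item In characteristic $p$ a variety is not determined by its multilinear identities. We do not describe the prime varieties with a given multilinear part.
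\item Kemer's classification led to his representability theorem. One may ask whether the multilinear identities of every algebra satisfying an identity are those of an algebra in some $\Ver_{p^n}$.
\item Theorem \ref{embed} applies to the quotient of the category of tilting modules for $SL_N$ by any prime tensor ideal. It would be good to write the resulting functors explicitly in terms of the ${}^p\mathrm{JW}_i$.
\end{enumerate}

\section{Definition of the algebras $M(X)$ and $Q(X)$}

\subsection{Rank}
We fix a prime $p$. The letter $k$ denotes a field of characteristic $p$, and $K$ an algebraically closed one. Monoidal categories and functors are symmetric. They are linear unless we say otherwise.

Put $a_N=\sum_{\sigma\in S_N}\mathrm{sgn}(\sigma)\sigma$. The \emph{rank} $\rk X$ of an object is the supremum of the $N$ such that $a_N$ is non-zero on $X^{\ot N}$. This is the alternating dimension of \cite{CEO1}.

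A \emph{tensor category} over $K$ is an essentially small rigid abelian monoidal category with $\End(\one)=K$ whose objects have finite rank. By Section \ref{growth}, the last condition amounts to moderate growth. A \emph{tensor functor} is an exact monoidal functor. It is automatically faithful. We write $\langle X\rangle$ for the subcategory of subquotients of sums of tensor words in $X$ and $X^*$.

\subsection{The categories $\Ver_{p^n}$}
Let $\Tilt$ be the additive Karoubi envelope of the Temperley-Lieb category over $K$ with loop value $-2$. It is the category of tilting modules for $SL_2$, and the image of ${}^p\mathrm{JW}_i$ is the indecomposable module $T(i)$ \cite{BLS}. Put $V=T(1)$. Let $\cJ_n$ be the ideal of maps factoring through sums of $T(i)$ with $i\geq p^n-1$.

There is a finite tensor category $\cV_n=\cV_n(K)=\Ver_{p^n}$, functorial in $K$, and a full monoidal functor $\Sigma_n\colon\Tilt\to\cV_n$ with kernel $\cJ_n$. Put $U_n=\Sigma_nV$. We use the following facts from \cite{BEO}.

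\begin{enumerate}
\item[(V1)] The functor $\Sigma_n$ is faithful on the $T(i)$ with $i\leq p^n-2$. The indecomposable projectives of $\cV_n$ are the $\Sigma_nT(i)$ with $p^{n-1}-1\leq i\leq p^n-2$, and the first one is simple. The category $\cV_1=\Tilt/\cJ_1$ is semisimple.
\item[(V2)] For $n\geq2$ we have $\cV_{n-1}\subset\cV_n$. The simple objects of $\cV_n$ are, without repetition, the $\Sigma_nT(i)\ot S$ with $0\leq i<p$ and $S$ simple in $\cV_{n-1}$.
\item[(V3)] The Frobenius-Perron dimension of $\Sigma_nT(i)$ is the character of $T(i)$ evaluated at $\exp(\pi\sqrt{-1}/p^n)$. So $\FP U_n=2\cos(\pi/p^n)$, and for $n\geq 2$ a simple object outside $\cV_{n-1}$ has at least this dimension.
\item[(V4)] The invertible objects are $\one$ and $\Sigma_1T(p-2)$. For odd $p$ the latter is the odd line $\Pi$, and $\cV_n=\cV_n^+\bt\sVec$ for a subcategory $\cV_n^+$. Every tensor functor out of $\cV_n$ is fully faithful.
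\end{enumerate}
We also need two further results.
\begin{enumerate}
\item[(V5)] The proper tensor ideals of $\Tilt$ are $0$ and the $\cJ_m$ with $m\geq1$ \cite{C2}. A monoidal functor from $\Tilt$ to a tensor category accordingly extends to a tensor functor from $\Rep SL_2$ \cite{CEH} or from $\cV_m$ \cite{BEO,C1}.
\item[(V6)] Two tensor functors from a tensor category to $\cV_n$ are isomorphic. By \cite{CEO2} this follows from geometric reductivity \cite{C3} and maximal nilpotence \cite{CFNO}. We use it only for Theorem \ref{main}(3).
\end{enumerate}

\subsection{Multilinear identities}
A \emph{T-ideal} is an ideal of the free non-unital associative $k$-algebra on $x_1,x_2,\dots$ that is stable under substitutions. A proper T-ideal is \emph{verbally prime}, and its variety is \emph{prime}, if it contains a product of two T-ideals only when it contains one of them.

\begin{defn}
A \emph{multilinear ideal} $\Gamma$ is the set of multilinear polynomials in a T-ideal. It is \emph{prime} if $x_1\notin\Gamma$, and $fzg\notin\Gamma$ for all multilinear $f,g\notin\Gamma$. Here $f$ and $g$ are written in disjoint variables and $z$ is a new variable.
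\end{defn}

The multilinear part of a verbally prime T-ideal is prime. Conversely, if $\Gamma$ is prime, a T-ideal that is maximal among those with multilinear part $\Gamma$ is verbally prime.

Let $A$ be an associative algebra in $\cV_n(K)$, where $K\supset k$. A multilinear polynomial of degree $r$ over $k$ defines a map $A^{\ot r}\to A$. Those that define the zero map form a multilinear ideal $\Id(A)$.

\begin{defn}
For a non-zero $X\in\cV_n(K)$ let $M(X)=X\ot X^*$ be its matrix algebra. For odd $p$ let $\Cl=\one\oplus\Pi$ be the superalgebra generated by an odd element $\varepsilon$ with $\varepsilon^2=1$, and put $Q(X)=M(X)\ot\Cl$.
\end{defn}

\begin{thm}\label{main}
Let $k$ be a field of characteristic $p$. Consider the algebras $M(X)$ and, for odd $p$, $Q(X)$, where $0\neq X\in\cV_n(K)$, $n\geq1$, and $K\supset k$ is algebraically closed.
\begin{enumerate}
\item For each such algebra $A$, the multilinear ideal $\Id(A)$ is non-zero and prime.
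\item Every non-zero prime multilinear ideal is of this form.
\item Two such algebras, defined over $K_1$ and $K_2$, have the same ideal if and only if they become isomorphic under some $k$-embeddings of $K_1$ and $K_2$ in an algebraically closed field.
\end{enumerate}
\end{thm}

\begin{exa}
Taking for $X$ a super vector space gives Kemer's list. Taking $X=U_n$ gives a prime variety all of whose multilinear identities can be read in the Temperley-Lieb category. Indeed, a multilinear polynomial of degree $r$ defines a morphism $V^{\ot 2r}\to V^{\ot2}$. It is an identity of $M(U_n)$ exactly when this morphism lies in the tensor ideal generated by ${}^p\mathrm{JW}_{p^n-1}$.
\end{exa}

\begin{cor}
Let $\Gamma\neq0$ be a multilinear ideal and $f$ a multilinear polynomial. Some product $fz_1fz_2\cdots f$, in disjoint variables, lies in $\Gamma$ if and only if $f$ vanishes on every $M(X)$ and $Q(X)$ on which $\Gamma$ vanishes.
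\end{cor}
\begin{proof}
A multilinear ideal that is maximal among those containing $\Gamma$ and none of these products is prime. Now apply parts (1) and (2) of the theorem.
\end{proof}

A monoidal category is \emph{integral} if $\id_\one\neq0$ and $f\ot g\neq0$ for all non-zero morphisms $f$ and $g$. We will derive Theorem \ref{main} from the following result.

\begin{thm}\label{embed}
Let $\cP$ be an integral $k$-linear monoidal category whose objects are the tensor words in finitely many objects of finite rank. Then there is a faithful monoidal functor $\cP\to\cV_n(K)$ for some $n$ and some $K\supset k$.
\end{thm}

\section{Some properties of objects of finite rank}\label{rank}

\subsection{Rank and growth}\label{growth}
The next lemma is essentially known; compare \cite[Section 4]{CEO1} and \cite{K2}.

\begin{lem}\label{rk}
\begin{enumerate}
\item If $\rk X\leq r$, every element of $kS_N$ that kills $(k^r)^{\ot N}$ kills $X^{\ot N}$. Moreover $\rk X^*=\rk X$, $\rk(X\oplus Y)\leq\rk X+\rk Y$ and $\rk(X\ot Y)\leq\rk X\cdot\rk Y$.
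\item In a rigid abelian category in which $\End(\one)$ is a field, $\rk X\geq\rk X'+\rk(X/X')$ for $X'\subset X$. In particular the length of $X$ is at most $\rk X$.
\item For every $c$ there is $N\geq1$ such that $a_N$ kills all $kS_N$-modules of dimension at most $c^N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The annihilator $J_r\subset kS_N$ of $(k^r)^{\ot N}$ is generated by $a_{r+1}$ \cite{DP}. If $N>rs$, the element $\sum\mathrm{sgn}(\sigma)\,\sigma\ot\sigma$ kills $(k^r\ot k^s)^{\ot N}$, so it lies in $J_r\ot kS_N+kS_N\ot J_s$. This gives the bound for $X\ot Y$. The other two assertions are immediate.

(2) On the graded piece $X'^{\ot r}\ot(X/X')^{\ot s}$ of $X^{\ot(r+s)}$, the diagonal component of $a_{r+s}$ is $a_r\ot a_s$.

(3) The element $a_N$ spans the socle of the projective summand $P(\mathrm{sgn})$ of $kS_N$. So a module that it does not kill has dimension at least $\dim P(\mathrm{sgn})=\dim P(k)$. By \cite[Theorem 24.4]{Ja}, the Specht module of the partition $\lambda$ with $m$ rows of length $p^s-1$ has a trivial submodule. For $N=|\lambda|$, Brauer reciprocity gives $\dim P(k)\geq\dim S^\lambda$. By the hook formula $(\dim S^\lambda)^{1/N}\to m$ as $s\to\infty$. Take $m>c$.
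\end{proof}

Consider a rigid abelian category with $\End(\one)=K$ and objects of finite length. For $L$ simple with injective hull $I_L$, the functor $\omega_L=\Hom(-,I_L)^*$ is exact and $\dim\omega_L(X)=[X:L]$. So $\omega=\bigoplus_L\omega_L$ is exact and faithful, though not monoidal. Applying (3) to $\omega(X^{\ot N})$, we see that a bound $c^N$ on the lengths of the $X^{\ot N}$ bounds $\rk X$ in terms of $c$. Conversely these lengths are at most $(\rk X)^N$.

\subsection{Cramer's rule}

\begin{lem}\label{cramer}
Let $f\colon X\to Y$ be a map between dualizable objects in a non-zero monoidal category, with $\rk X<\infty$. There are a dualizable $W$, a non-zero $w\colon W\to\one$ and $g\colon W\ot Y\to X$ such that
\[
\rho_f=w\ot\id_X-g\circ(\id_W\ot f)\colon W\ot X\to X
\]
satisfies $f\circ\rho_f=0$.
\end{lem}
\begin{proof}
Let $r\geq0$ be maximal with $a_rf^{\ot r}\neq0$. Let $w$ be the corresponding map from $W=X^{\ot r}\ot Y^{*\ot r}$ to $\one$. Expand $a_{r+1}f^{\ot(r+1)}=0$. The permutations that fix the last strand contribute $w\ot f$. In every other term, the last input enters one copy of $f$ and the last output leaves a different copy. So these terms add up to a map of the form $-f\circ g\circ(\id_W\ot f)$.
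\end{proof}

\begin{prop}\label{abelian}
Let $\cQ$ be a Grothendieck abelian category with a cocontinuous monoidal structure and a simple unit. Its dualizable objects of finite rank are closed under kernels and cokernels. If $\End(\one)$ is algebraically closed, they form a tensor category.
\end{prop}
\begin{proof}
Let $f\colon X\to Y$ be a map between such objects, and let $N\in\cQ$. We claim that
\[
\theta\colon(\ker f)\ot N\to\ker(f\ot\id_N)
\]
is an isomorphism. The map $\rho_f\ot\id_N$ induces $\rho\colon W\ot\ker(f\ot\id_N)\to(\ker f)\ot N$. By the formula for $\rho_f$, both $\theta\circ\rho$ and $\rho\circ(\id_W\ot\theta)$ equal $w\ot\id$. As $\one$ is simple, $w\ot\id_{N'}$ is onto for every object $N'$. So the first equality shows that $\theta$ is onto, and the second that $\ker\theta=0$.

The internal Hom from $\operatorname{coker}f^*$ to $N$ is $\ker(f\ot\id_N)$. The claim therefore says that $\operatorname{coker}f^*$ is dualizable, with dual $\ker f$. It has finite rank because it is a quotient of $X^*$. Now exchange $f$ and $f^*$, and use Lemma \ref{rk}(1).
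\end{proof}

\begin{rem}\label{scalars}
Let $K$ be an algebraically closed extension of the field $K_0=\End(\one)$. Then $K\ot_{K_0}\one$ is a simple algebra in $\cQ$, so the proposition applies to its modules. We obtain a tensor category $\cQ_K$ over $K$. Extension of scalars to $K$ is faithful.
\end{rem}

\subsection{The generic point}

\begin{prop}\label{hull}
A small integral monoidal category $\cP$ whose objects have finite rank admits a faithful monoidal functor to a tensor category over some $K\supset k$.
\end{prop}
\begin{proof}
Consider the groupoid of finite sets $S$ in which each element is labelled by an object of $\cP$ and is declared an input or an output. Let $S_{\rm in}$ and $S_{\rm out}$ be the tensor products of the labels of the inputs and of the outputs. Functors from this groupoid to vector spaces have the exact tensor product
\[
(M\ot N)(S)=\bigoplus_{S=S'\sqcup S''}M(S')\ot N(S'').
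\]
The tensor product of $\cP$ makes $Z(S)=\Hom(S_{\rm in},S_{\rm out})$ a commutative algebra, in which products of non-zero elements are non-zero.

Call a $Z$-module \emph{torsion} if each of its elements is killed by a non-zero element of some $Z(S)$. These modules form a localizing subcategory. If $T$ is torsion then so is $\Tor_i^Z(T,N)$ for all $i$ and $N$, as one sees by resolving $N$ by modules $Z\ot M$. Hence $\ot_Z$ descends to the quotient $\cQ$ of the category of $Z$-modules by the torsion ones. The unit of $\cQ$ is simple, since $Z$ is not torsion and its proper quotients are.

For objects $X,Y$ define a module by $M^Y_X(S)=\Hom(S_{\rm in}\ot Y,S_{\rm out}\ot X)$. We omit an index equal to $\one$. Let $r=\rk X$, and view $a_r$ as a non-zero element $D\in Z(S)$, where $S$ has $r$ inputs and $r$ outputs labelled $X$. A permutation of $r+1$ strands that moves the last one joins the last input to an output in $S$, and an input in $S$ to the last output. So $a_{r+1}=0$ reads
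\begin{equation}\label{cut}
D\ot\id_X=\sum_j v_j\ot\xi_j,\qquad v_j\in M_X(S_j),\quad \xi_j\in M^X(S\setminus S_j).
\end{equation}

Consider the product map $M_X\ot_ZM^Y_{Y'}\to M^Y_{X\ot Y'}$. Its composite with $h\mapsto\sum_jv_j\ot(\xi_j\circ h)$, in either order, is multiplication by $D$. So it is invertible in $\cQ$. In particular
\[
M_X\ot M_Y\cong M_{X\ot Y}\quad\text{and}\quad M_X\ot M^X\cong M^X_X.
\]
The first isomorphism makes $X\mapsto M_X$ a monoidal functor. By the second, $\id_X\in M^X_X(\emptyset)$ is a coevaluation for the composition pairing $M^X\ot M_X\to Z$. Thus $M_X$ is dualizable. The functor is faithful: for $f\neq0$ the image of $M_f$ contains $f$, which is not torsion. We conclude by Remark \ref{scalars}.
\end{proof}

\section{Frobenius functors}\label{frob}

In this section and the next, $\cC$ is a tensor category over $K$.

\subsection{Tate cohomology}
Let $E\subset K$ be an additive subgroup of order $q=p^n>1$. It acts on $SL_2$-modules by upper unitriangular matrices. The module $T(q-1)$ consists of the polynomials of degree less than $q$, so it is free over $E$. Likewise $T(p^{n-1}-1)$ is free over every proper subgroup.

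An object of $\cC\bt\cV_n$ is a contravariant linear functor from the projectives of $\cV_n$ to $\cC$. By (V1) we may regard these projectives as tilting modules $P$. For $M\in\cC$ with an action of $E$, define $H^i(M)\in\cC\bt\cV_n$ by
\[
H^i(M)(P)=\hat H^i(E,P^*\ot M).
\]
These functors have long exact sequences, kill objects induced from proper subgroups, and commute with exact linear functors in $\cC$. We have $H^i(M)=H^0(M[i])$, where $M[i]=\Omega^{-i}K\ot M$.

Tensoring invariants makes $H^0$ lax monoidal. So $R=H^0(K)$ is a commutative algebra in $\cV_n$, and there are natural maps
\[
\mu\colon H^0(M)\ot_RH^0(M')\to H^0(M\ot M').
\]
For $T$ tilting, adjunction gives $H^0(T\ot M')=\Sigma_nT\ot H^0(M')$. Hence $\mu$ is invertible when $M=T$.

\begin{prop}\label{tate}
\begin{enumerate}
\item The algebra $R=\bigoplus_{j=0}^{q-2}R_j$ is graded, $R_0=\one$, and $R$ is generated by the quotient $R_1$ of $U_n$. The object $R_{q-2}$ is invertible, and there is an exact sequence
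\begin{equation}\label{koszul}
0\to R_{q-2}\to R\to U_n\ot R\to R\to\one\to0.
\end{equation}
\item Each $H^i(M)$ is flat over $R$, and $\mu$ is always invertible.
\item Put $\fm=R_{>0}$ and $O(M)=H^0(M)/\fm H^0(M)$. Then $O$ is monoidal and $O(M)\cong R_{q-2}\ot O(M[1])$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $P=T(i)$ with $i\leq q-2$. An element $t\in E$ acts on $P^*$ by a polynomial in $t$ of degree at most $i$. So the $E$-invariants are the invariants of the whole unitriangular group. The norm is zero, because $\sum_{t\in E}t^r=0$ for $0\leq r\leq q-2$. Grading by weight, we get
\[
R(P)=\bigoplus_{j\leq i}\Hom_{SL_2}(P,\Sym^jV).
\]
A map $P\to\Sym^jV$ lifts to $V^{\ot j}$, since the kernel of $V^{\ot j}\to\Sym^jV$ has a good filtration. This proves the first sentence of (1), and that $R_{q-2}\neq0$.

The sequence $0\to K\to V\to K\to0$ of $E$-modules gives a complex $R\to U_n\ot R\to R$. Its maps raise the degree by one, it is exact in the middle, and its cokernel is $\one$. Tensoring it with $H^0(M)$ gives $H^0(M)\to H^0(V\ot M)\to H^0(M)$, which is also exact in the middle. Hence $\Tor_1^R(\one,H^0(M))=0$. Then $\Tor_1^R(-,H^0(M))$ vanishes on all modules killed by $\fm$. As $\fm$ is nilpotent, $H^0(M)$ is flat.

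Let $N$ be the kernel of $R\to U_n\ot R$. The connecting map identifies $O(M)$ with the kernel of $H^1(M)\to U_n\ot H^1(M)$, which is $N\ot_RH^1(M)$ by flatness. Taking $M=K[-1]$ shows that $\fm N=0$. Therefore
\begin{equation}\label{shift}
O(M)\cong N\ot O(M[1]).
\end{equation}
Taking $M=K$ shows that $N$ is invertible. It contains $R_{q-2}$, so $N=R_{q-2}$.

It remains to treat $\mu$. Suppose first that $\cC=\Vect$. As a map between flat modules, $\mu$ is invertible if its reduction $\bar\mu$ modulo $\fm$ is. The isomorphism \eqref{shift} is induced by the stable map $M\to M[1]$ given by the class of $V$. By naturality it identifies $\bar\mu_{M,M'}$ with $\id_N\ot\bar\mu_{M[1],M'}$. So $\mu$ is invertible for $M=K[i]$, for all $i$. Both sides of $\mu$ are homological in $M$, and $K$ generates the stable category of $E$. The five lemma finishes this case.

In general, $\mu$ is the image under $\ot\colon\cC\bt\cC\to\cC$ of the analogous map with target $H^0(M\bt M')$. That map is invertible, because it becomes so under the faithful exact functor $\omega\bt\omega$.
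\end{proof}

Let $E$ permute the factors of $X^{\ot E}$ by translation, and put
\[
\Psi^i(X)=H^i(X^{\ot E}),\qquad \Psi=\Psi^0,\qquad \Phi(X)=O(X^{\ot E}).
\]
We write $\Psi_E$ and $\Phi_E$ when $E$ varies. The functors $\Psi$ and $\Phi$ are monoidal, raise scalars to the power $q$, and commute with tensor functors. If $\Phi(X)=0$, then all $\Psi^i(X)$ vanish.

A subobject $X'\subset X$ induces a filtration of $X^{\ot E}$ with ends $X'^{\ot E}$ and $(X/X')^{\ot E}$. The other pieces are sums of objects induced from proper subgroups. So the $\Psi^i$ have long exact sequences, and $\Psi$ and $\Phi$ are additive.

For $E=\FF_p$ the functor $O$ is the semisimplification of $\Rep E$. So $\Fr=\Phi_{\FF_p}$ is the Frobenius functor of \cite{Os,CEO1}, about which we use the following.

\begin{thm}[{\cite[Theorem 1.1]{CEO1}}]\label{ceo}
If $\Fr$ is exact on $\cC$, there is a tensor functor $\cC\to\cV_1$.
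\end{thm}

\subsection{A criterion for exactness}
Let $\sI_N(X)$ be the set of simple $\FF_pS_N$-modules whose primitive idempotents are non-zero on $X^{\ot N}$. Equivalently, it is the set of composition factors of $\omega(X^{\ot N})$. The sequence $\sI(X)=(\sI_N(X))_N$ is the inductive system of $X$ in the sense of \cite{C4}. It has the following properties.
\begin{itemize}
\item It depends only on the composition factors of $X$, and $\sI(X^*)=\sI(X)$.
\item The systems $\sI(X)$ and $\sI(Y)$ determine $\sI(X\ot Y)$ by Kronecker products, and $\sI(X\oplus Y)$ by induction.
\item Tensoring $X$ with an invertible object does not change $|\sI_N(X)|$.
\item For an additive monoidal functor $F$ we have $\sI(FX)\subset\sI(X)$. Equality holds if $F$ kills no non-zero object.
\end{itemize}

Let $d(X)$ be the largest $N$ for which $\sI_N(X)$ contains all simple modules. It is finite by Lemma \ref{rk}(1), as the factors of $(k^r)^{\ot N}$ are labelled by partitions with at most $r$ rows. Every simple $S_{N+1}$-module is a quotient of one induced from a simple $S_N$-module. Hence
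\begin{equation}\label{strict}
d(X')<d(X)\quad\text{for every proper subquotient $X'$ of $X$.}
\end{equation}

For a non-zero map $f\colon Y\to\one$, let $\fa_f\subset R$ be the image of $\Psi(f)$. It is an ideal, and $\fa_{f\ot f'}=\fa_f\fa_{f'}$.

\begin{lem}\label{kill}
For every short exact sequence $0\to X'\to X\to X''\to0$ there is a non-zero $f$, independent of $E$, such that $\fa_f$ kills the homology of $0\to\Psi X'\to\Psi X\to\Psi X''\to0$.
\end{lem}
\begin{proof}
Pull back $X\ot X''^*\to X''\ot X''^*$ along the coevaluation. This gives an epimorphism $f''\colon Y''\to\one$ such that $f''\ot\id_{X''}$ lifts to $X$. So $\fa_{f''}$ kills the cokernel on the right. The dual sequence gives $f'\colon Y'\to\one$ such that $f'\ot\id_{X'}$ extends to $Y'\ot X$. So $\fa_{f'}$ kills the kernel on the left. There is no homology in the middle. Take $f=f'\ot f''$.
\end{proof}

\begin{prop}\label{crit}
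\begin{enumerate}
\item If $f\colon Y\to\one$ is non-zero and $d(\Phi Y)=d(Y)$, then $\fa_f\neq0$.
\item If $\fa_f\neq0$ for all non-zero $f$, then $\Phi$ is exact.
\item The functor $\Phi$ is exact on $\langle X\rangle$ if and only if $\sI(\Phi X)=\sI(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) If $\Psi(f)=0$, then $\Psi(\ker f)\to\Psi(Y)$ is onto, and so is $\Phi(\ker f)\to\Phi(Y)$. Thus $d(\Phi Y)\leq d(\ker f)<d(Y)$.

(2) No $\fa_f$ is nilpotent, so each equals $R$. By Lemma \ref{kill}, $\Psi$ is exact. By flatness so is $\Phi$.

(3) An exact $\Phi$ is faithful, which gives one direction. Conversely, suppose $\sI(\Phi X)=\sI(X)$. Then $\sI(\Phi Y)=\sI(Y)$ for every sum $Y$ of words in $X$ and $X^*$. Suppose that $\Phi$ kills a non-zero subquotient $Z$ of such a $Y$. Choose a filtration with $\operatorname{gr}Y=Z\oplus Y'$, and let $N=d(Y)$. By \eqref{strict} some non-zero idempotent $e\in\FF_pS_N$ kills $Y'^{\ot N}$. So $\operatorname{gr}(eY^{\ot N})$ is a summand of a sum of words containing $Z$. The long exact sequences give $\Phi(eY^{\ot N})=0$, which contradicts $d(\Phi Y)=N$. Hence $\Phi$ kills no non-zero object of $\langle X\rangle$, and (1) and (2) apply.
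\end{proof}

\subsection{Every object survives somewhere}

\begin{prop}\label{survive}
For every non-zero $Z\in\cC$ there is $E$ with $\Phi_E(Z)\neq0$.
\end{prop}
\begin{proof}
We use the rank variety $V_A(M)\subset K\ot_{\FF_p}A$ of a module over an elementary abelian group $A$ of order $p^n$ \cite[Chapter 5]{Be}. It is zero exactly for projective modules, it is compatible with restriction and inflation, and $V_A(M\ot M')=V_A(M)\cap V_A(M')$. Call $\alpha\in K\ot A$ \emph{generic} if its coordinates $\alpha_i$ are $\FF_p$-independent, that is, if it does not come from a proper subgroup.

Given a generic $\alpha$, choose a non-zero solution $(\lambda_i)$ of
\[
\sum_i\alpha_i\lambda_i^{p^j}=0\qquad(0\leq j\leq n-2).
\]
It exists because these $n-1$ equations become linear in the $\lambda_i$ after taking roots. The $\lambda_i$ are $\FF_p$-independent. Otherwise, express them in a basis of their $\FF_p$-span; the Moore determinant of that basis is non-zero, so we would get an $\FF_p$-relation among the $\alpha_i$. Thus the $\lambda_i$ embed $A$ in $K$.

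The module $T(p^{n-1}-1)$ is the product of the Frobenius twists $T(p-1)^{(j)}$ for $0\leq j\leq n-2$. The variety of the $j$-th factor is the hyperplane $\sum_i y_i\lambda_i^{p^j}=0$. So the variety of the product is the line $K\alpha$. Over a $p$-group, $\hat H^0$ vanishes only on projective modules. Hence, for this embedding,
\begin{equation}\label{support}
O(M)\neq0\iff\alpha\in V_A(\omega M).
\end{equation}

Replacing $Z$ by $Z\ot Z^*$, we may assume $\one\subset Z$. For $N>(p-1)\rk Z$ the symmetrizer kills $Z^{\ot N}$, by Lemma \ref{rk}(1). As $\omega(Z^{\ot N})$ has non-zero invariants, it is not projective over $S_N$. By Chouinard's theorem it is not projective over some elementary abelian $A\subset S_N$. Take $A$ minimal. Then the variety contains a generic $\alpha$.

Now $Z^{\ot N}$ is the product of the $Z^{\ot A/A_0}$ over the orbits $A/A_0$, and some orbit is not a point. By \eqref{support} and monoidality, $\alpha$ lies in the variety of that factor. The image of $\alpha$ in $K\ot(A/A_0)$ is again generic. Apply \eqref{support} to the group $A/A_0$.
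\end{proof}

\subsection{Comparison with $\Fr$}
Put $s(X)=\rk(X\ot X^*)$. This number cannot increase under an additive monoidal functor. Let $L\bt S$ be a composition factor of $\Phi_E(X)$. Then $(L\ot L^*)\bt\one$ is a subquotient of $\Phi_E(X\ot X^*)$, so $s(L)\leq s(X)$. By Lemma \ref{rk}(2), equality forces $\Phi_E(X)=L\bt S$ with $S$ invertible.

\begin{lem}\label{chain}
Suppose that $\Phi_E(X)$ has a composition factor $L\bt S$ with $s(L)=s(X)$. Then $\Fr X=L_1\bt S_1$ with $S_1$ invertible, and $|\sI_N(\Fr X)|\geq|\sI_N(\Phi_EX)|$ for all $N$.
\end{lem}
\begin{proof}
On $\Rep E$ the monoidal functor $O$ preserves categorical dimensions. Apply this to the modules $\omega_{L'}(X^{\ot E})$. In the commutative ring $K_0(\cC)\ot K$ we obtain
\[
[X]^q=\sum\dim(S')\,[L'],
\]
where the sum is over the composition factors $L'\bt S'$ of $\Phi_E(X)$. In our case this says $[X]^q=\pm[L]$.

We can also compute $[X]^q$ by using the formula for $\Fr$ repeatedly, $n$ times. So there are $X=L_0,L_1,\dots,L_n=L$ such that $\Fr L_i$ has a composition factor $L_{i+1}\bt S_{i+1}$. All $s(L_i)$ must be equal. Hence $\Fr L_i=L_{i+1}\bt S_{i+1}$ with $S_{i+1}$ invertible, and
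\[
|\sI_N(\Fr X)|=|\sI_N(L_1)|\geq\dots\geq|\sI_N(L_n)|=|\sI_N(\Phi_EX)|.\qedhere
\]
\end{proof}

\section{The embedding theorem}\label{tameness}

\subsection{Weights}
Take $E=\FF_q$ with $q=p^n$ and $n\geq2$, and write $\Phi_n=\Phi_E$. The Borel subgroup $B$ of $SL_2(\FF_q)$ permutes $\FF_q$ by the maps $z\mapsto t^2z+b$, so it acts on $X^{\ot\FF_q}$.

For any $B$-object $M$, the diagonal torus grades $H^i(M)$ and $O(M)$ by \emph{weights} in $\mathbb Z/(q-1)$. The piece $R_j$ has weight $j$. The equivariant form of the sequence behind \eqref{shift} is $0\to K_2\to V\ot K_1\to K\to0$, where subscripts denote weights. Since $2+(q-2)\equiv1$, we get:
\begin{equation}\label{weights}
\parbox{0.8\textwidth}{if $O(M)$ has weight $\chi$, the $j$-th $\fm$-adic piece $R_j\ot O(M[i])$ of $H^i(M)$ has weight $\chi+j-i$.}
\end{equation}
These $q-1$ weights are distinct.

Call $M$ \emph{pure} if $O(M)$ has weight $0$ and all its composition factors $L\bt S$ have $S\in\cV_{n-1}$. This means that $O(M)(P)_\chi=0$ for a fixed finite list of pairs $(P,\chi)$. The object $O(M)(P)_\chi$ is obtained from $M$ by taking kernels and cokernels of matrices over $\FF_q[B]$. It therefore makes sense in any $K$-linear abelian category, and it commutes with exact linear functors and with ultraproducts.

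\begin{lem}\label{pure}
Let $0\to M'\to M\to M''\to0$ be an exact sequence of $B$-objects of $\cC$, with $M'$ and $M''$ pure. Then $O$ takes it to an exact sequence, and $M$ is pure.
\end{lem}
\begin{proof}
Using $\omega$ we may assume $\cC=\Vect$. By \eqref{weights}, $H^0(M'')$ is generated by its part of weight $0$, whose factors lie in $\cV_{n-1}$. The part of weight $0$ of $H^1(M')$ is $U_n\ot R_{q-2}^{-1}\ot O(M')$. By (V2) none of its factors lies in $\cV_{n-1}$. So the connecting map $H^0(M'')\to H^1(M')$ vanishes. Tensoring with $H^{-1}(K)$ shows that the preceding connecting map vanishes too. Thus $H^0$ is exact on the sequence, and by flatness so is $O$.
\end{proof}

\begin{defn}
An object $X$ is \emph{tame} if, for all large $n$, the object $X^{\ot\FF_q}$ is pure and $\sI(\Phi_nX)=\sI(X)$.
\end{defn}

Tensor functors preserve and reflect tameness. Tensor products of tame objects are tame. So are extensions of tame objects, by Lemma \ref{pure} and the properties of $\sI$.

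\begin{prop}\label{vertame}
Every object of $\cV_m$ is tame.
\end{prop}
\begin{proof}
We first show, by induction on $m\leq n$, that $\Phi=\Phi_n$ is exact on $\cV_m$. This is clear for $m=1$. Let $m\geq2$ and write $T_i=\Sigma_mT(i)$.

A projective $P$ is a summand of $P\ot Z\ot Z^*$ for every $Z\neq0$. So if $\Phi$ is not exact, it kills all projectives, by Proposition \ref{crit}(3). One of them is simple, of the form $T_i\ot S$ in (V2). As $\Phi(S)\neq0$ by induction, $\Phi(T_i)=0$ with $i<p$. So $\Phi\Sigma_m$ has kernel $\cJ_1$. Thus $\Phi(T_p)=0$, and $\Phi(A)$ is invertible for $A=T_{p-2}$.

The non-zero maps $T(p-2)\to T(p)\to T(p-2)$ have composite zero, and $A$ is simple. Hence $T_p$ has a filtration with pieces $A,W,A$. By (V3), $\FP W=2\cos(\pi/p^{m-1})$ and $W\in\cV_{m-1}$. Since all $\Psi^i(T_p)$ vanish, there is an exact sequence
\[
\Psi^0(A)\to\Psi^{-1}(A)\to\Psi^0(W)\to\Psi^1(A)\to\Psi^0(A).
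\]
The outer maps preserve weights. By \eqref{weights} they land in the last $\fm$-adic piece, which is invertible. Therefore
\[
\FP R\cdot\FP\Phi(W)\ \geq\ 2\FP R-2\ =\ \FP R\cdot\FP U_n,
\]
where the equality comes from \eqref{koszul}. But $\Phi$ is exact on $\cV_{m-1}$, so $\FP\Phi(W)=\FP W<\FP U_n$. This contradiction proves exactness.

Now let $n>m$. By exactness it suffices to prove purity for the generator $U_m$, which we may assume non-zero. The object $\Phi(U_m)$ has dimension $2\cos(\pi/p^m)<2$. So it is a simple object $L\bt S$ of a single weight $\chi$, and $S\in\cV_{n-1}$ by (V3). Self-duality gives $2\chi=0$, so $\chi=0$ if $p=2$.

If $p$ is odd, the odd power $U_m^{\ot(p^m-2)}$ has an invertible quotient $J$, by Proposition \ref{tate}(1). The group $B$ acts on $\FF_q$ by even permutations, so $\Phi(J)$ has weight $0$. Again $\chi=0$.
\end{proof}

\subsection{Uniformity}
The subgroup $E$ in Proposition \ref{survive} depends on the object. We now remove this dependence on each subcategory $\langle X\rangle$.

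\begin{prop}\label{alltame}
Every object $X$ of a tensor category $\cC$ is tame.
\end{prop}
\begin{proof}
We use induction on $s(X)$, for all tensor categories over all fields at once.

Index the subgroups $E$ by a letter $j$. Write $\Phi_j$, $\Psi_j$, $R^{(j)}$ and $\fa_{f,j}$ for the corresponding data, and $\cD_j=\cC\bt\cV_{n_j}$ for the target of $\Phi_j$. We twist the linear structure of $\cD_j$ so that $\Phi_j$ and $\Psi_j$ become linear. In this proof $\Phi_n$, $O$ and purity always refer to the field $\FF_q$ with $q=p^n$.

The sets $\{j:\Phi_j(Z)\neq0\}$, for $Z\neq0$, have the finite intersection property. To see this, apply Proposition \ref{survive} to tensor products. Fix an ultrafilter containing them. For every $Z$ and $N$ we then have
\begin{equation}\label{almost}
\sI_N(\Phi_jZ)=\sI_N(Z)\quad\text{for almost all }j.
\end{equation}

Suppose that for almost all $j$ some factor $L\bt S$ of $\Phi_j(X)$ has $s(L)=s(X)$. Lemma \ref{chain} and \eqref{almost} give $\sI(\Fr X)=\sI(X)$. By Proposition \ref{crit} and Theorem \ref{ceo}, $\langle X\rangle$ maps to $\cV_1$, so $X$ is tame. We may therefore assume that, for almost all $j$, all factors have $s(L)<s(X)$.

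\emph{Step 1: the limit of the $\Phi_j(X)$ is tame.} The objects of finite rank in the ultraproduct of the $\cD_j$ form a tensor category $\cD$ over an ultrapower of $K$. It contains $Y=(\Phi_jX)_j$, and $\sI(Y)=\sI(X)$ by \eqref{almost}. The object $Y$ has a finite filtration with pieces $(L_j\bt S_j)_j$, where $L_j$ and $S_j$ are simple.

The length of $L_j^{\ot N}$ is at most $s(X)^N$, so the $L_j$ have bounded rank. Thus $(L_j\bt\one)_j$ lies in $\cD$, and it is tame by induction.

By (V2), $S_j$ is a product of objects $\Sigma_mT(i)$ with $i<p$, one for each $m\leq n_j$. The length of $S_j\ot S_j^*$ is at most $s(X)$, so boundedly many of these factors differ from $\one$. Hence $(\one\bt S_j)_j$ is a finite product of objects $(\Sigma_{m_j}T(i))_j$. The Temperley-Lieb category is defined over $\FF_p$, so each of these is the image of $T(i)$ under a linear monoidal functor $\Tilt\to\cD$. By (V5) it is the image of an object of $\Rep SL_2$ or of some $\cV_m$ under a tensor functor. Both kinds of objects are tame, by Proposition \ref{vertame} and because $\Rep SL_2$ maps to $\Vect$. Therefore $Y$ is tame.

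\emph{Step 2: an exact form of the $\Psi_j$.} Let $\mathcal M$ be the ultraproduct of the categories of $R^{(j)}$-modules in $\cD_j$. Let $\mathcal N$ consist of the objects killed by $(\fa_{f,j})_j$ for some non-zero map $f$ to $\one$ in $\cC$. It is a Serre subcategory, because $\fa_{f\ot f'}=\fa_f\fa_{f'}$. By Lemma \ref{kill} the functor
\[
\Theta=(\Psi_j)_j\colon\cC\to\mathcal M/\mathcal N
\]
is exact. By \eqref{almost} and Proposition \ref{crit}(1), $\fa_{f,j}\neq0$ for almost all $j$. So a sequence of faithful modules never lies in $\mathcal N$. A non-zero flat $R^{(j)}$-module is faithful. Hence $\Theta$ is faithful.

\emph{Step 3: back to $X$.} Fix any $n$ so large that the two conditions defining tameness hold for $Y$. Let $Z=eX^{\ot N}$ be non-zero, where $e\in\FF_pS_N$ is an idempotent, and put $M=Z^{\ot\FF_q}$. We have $\Phi_j(M)=(e\,\Phi_j(X)^{\ot N})^{\ot\FF_q}$. By Step 1, for almost all $j$ this $B$-object is pure and $O(\Phi_jM)\neq0$.

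Fix such a $j$ and let $G$ be an $R^{(j)}$-module. By flatness, $G\ot_{R^{(j)}}\Psi_jM$ has a filtration with the pure pieces $(\fm^iG/\fm^{i+1}G)\ot\Phi_jM$. By Lemma \ref{pure} it is pure, and the functor
\[
G\mapsto O(G\ot_{R^{(j)}}\Psi_jM)
\]
is exact and kills no non-zero module. Apply this functor to $\fa\ot R^{(j)}\twoheadrightarrow\fa\hookrightarrow R^{(j)}$, for a non-zero ideal $\fa$. We find $\fa\cdot O(\Psi_jM)\neq0$.

So $\Psi_jM$ is pure and $O(\Psi_jM)$ is faithful, for almost all $j$. Thus $\Theta M$ is pure and $O(\Theta M)\neq0$. As $\Theta$ is exact and faithful, $M$ is pure and $\Phi_n(Z)=O(M)\neq0$. Varying $Z$ gives $\sI(\Phi_nX)=\sI(X)$, and $Z=X$ gives purity.
\end{proof}

\subsection{Extensions}

\begin{lem}\label{ext}
Suppose that all simple objects of $\cC$ lie in a tensor subcategory $\cC_0$ with a tensor functor to $\sVec$ (to $\Vect$ if $p=2$). Then there is a tensor functor $\cC\to\cV_2$.
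\end{lem}
\begin{proof}
Let $p$ be odd and put $G=\FF_p\rtimes\FF_p^\times\subset S_p$. The functors $X\mapsto\hat H^i(G,X^{\ot p})$ are additive and have long exact sequences, for the same reason as the $\Psi^i$. Since $H^1(G,K)=0$, the value of $\hat H^1$ on a super vector space is purely odd. So $\hat H^1(G,X^{\ot p})$ has no composition factor $\one$ when $X$ is simple, and hence for all $X$. For every non-zero $f\colon Y\to\one$, the map $\hat H^0(G,Y^{\ot p})\to\hat H^0(G,\one)=\one$ is therefore onto. Thus $\Psi_{\FF_p}(f)\neq0$. Proposition \ref{crit}(2) and Theorem \ref{ceo} finish this case.

Let $p=2$. If $\Rep G$ is a tensor subcategory, then $\mathcal O(G)$ is a simple ind-algebra with $\Hom(\one,\mathcal O(G))=K$. Proposition \ref{abelian}, applied to its modules, gives a tensor functor that sends the objects of $\Rep G$ to sums of copies of $\one$. Do this for $\cC_0$, and let $\cC_1$ be generated by the image. Its only simple object is $\one$.

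By Proposition \ref{crit}(3), the $Y\in\cC_1$ with $\sI(\Fr Y)=\sI(Y)$ form a tensor subcategory on which $\Fr$ is exact. As $\cV_1=\Vect$, it has the form $\Rep G$. Trivialize it in the same way to obtain $\cC_2$, and so on. The colimit $\cC_\infty$ is a tensor category whose only simple object is $\one$.

Here $R=\one$, and a short exact sequence gives a periodic exact sequence
\[
\cdots\to\Fr Y'\to\Fr Y\to\Fr Y''\xrightarrow{\ \delta\ }\Fr Y'\to\cdots.
\]
By construction, an extension of $\one$ by $\one$ in $\cC_\infty$ with $\delta=0$ splits. So $\Fr$ kills every non-split one.

Suppose that $Y\in\cC_\infty$ has length $3$ and simple socle. If $Y/\one\cong\one\oplus\one$, then $\delta$ kills $\Fr$ of some copy of $\one$ in $Y/\one$. The preimage of this copy splits, which is impossible. If $Y/\one$ is not split, take $Y'\subset Y$ of length $2$. Then $\Fr Y'=0$, so $\Fr Y\to\Fr(Y/Y')=\one$ is invertible. But this map factors through $\Fr(Y/\one)=0$.

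So there is no such $Y$. The injective hull of $\one$ has length at most $2$, and $\cC_\infty$ is finite. By \cite{EG}, a finite tensor category in characteristic $2$ in which products of simple objects are semisimple maps to $\Ver_4^+\subset\cV_2$.
\end{proof}

\subsection{Proof of Theorem \ref{embed}}
\begin{proof}
By Proposition \ref{hull} it suffices to map a tensor category $\cC=\langle X\rangle$ to some $\cV_n$. By Propositions \ref{alltame} and \ref{crit}, $\Phi=\Phi_n$ is exact on $\cC$ for some $n\geq2$.

Let $\tau$ be the semilinear autoequivalence of $\cV_n$ induced by $\lambda\mapsto\lambda^q$. The rule $L\bt S\mapsto\Phi(L)\ot(\one\bt\tau S)$ defines a semilinear tensor endofunctor of $\cC\bt\cV_n$. Let $F_i\colon\cC\to\cC\bt\cV_n$ be the restriction of its $i$-th power.

The length of $F_i(X)$ is non-decreasing in $i$ and at most $\rk X$, so it is eventually constant. From then on, $\Phi(L)$ is simple for every composition factor $L\bt S$ of $F_i(X)$. The sum of the $s(L)$ is then non-increasing, so it too is eventually constant. Thus, for large $i$, every such $L$ satisfies the hypothesis of Lemma \ref{chain}.

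Fix such an $i$, and let $\cC_0$ be generated by these objects $L$. Since $\sI(\Phi L)=\sI(L)$, the lemma gives $\sI(\Fr L)=\sI(L)$. The same then holds for their direct sum. So $\Fr$ is exact on $\cC_0$, and $\cC_0$ maps to $\cV_1$.

For a simple $Y\in\cV_1$ one has $\Fr Y=J\bt(J\ot Y)$ with $J$ invertible \cite[Section 3]{Os}. By Lemma \ref{chain} the second factor of $\Fr L$ is invertible. So the image of $L$ is a sum of invertible objects, and $\cC_0$ maps to $\sVec$ (to $\Vect$ if $p=2$).

Let $\cC'\subset\cC$ consist of the objects whose composition factors lie in $\cC_0$. Then $F_i$ lands in $\cC'\bt\cV_n$, and Lemma \ref{ext} gives
\[
\cC\to\cC'\bt\cV_n\to\cV_2\bt\cV_n\xrightarrow{\ \ot\ }\cV_n.
\]
Composing with $\tau^{-i}$ makes this functor linear.
\end{proof}

\section{Simple algebras and their identities}\label{simple}

\subsection{Prime algebras are Azumaya}
Algebras in this subsection and the next are unital and non-zero. An algebra $A$ in $\cV_m$ is \emph{prime} if products of non-zero ideals are non-zero. It is \emph{Azumaya} if the two-sided multiplication $A\ot A^{\rm op}\to M(A)$ is invertible. In that case $Y\mapsto A\ot Y$ is an equivalence from $\cV_m$ to $A$-bimodules, so $A$ is simple. The algebras $M(X)$ and $\Cl$ are Azumaya, and so are tensor products of Azumaya algebras.

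The main theorem of \cite{CSZ} says that an algebra without non-zero nilpotent ideals in a finite tensor category is a product of simple algebras, and that its modules form an exact module category. In particular prime algebras are simple.

\begin{lem}\label{azumaya}
A prime algebra $A$ in $\cV_m$ is Azumaya.
\end{lem}
\begin{proof}
The centre $Z$ of $A$ is prime. By \cite{CSZ} its modules form a tensor category. By (V4) the functor $Y\mapsto Y\ot Z$ is fully faithful. So $\Hom(Y,Z)=\Hom(Y,\one)$ for all $Y$, and $Z=\one$.

Let $C$ be the image of $A\ot A^{\rm op}$ in $M(A)$. As $A$ is a simple faithful $C$-module, $C$ is prime. So the $C$-modules form an indecomposable exact module category. In it, the internal endomorphism algebra of $A$ is $Z=\one$. By \cite[Theorem 7.10.1]{EGNO}, $Y\mapsto A\ot Y$ is an equivalence from $\cV_m$ to $C$-modules.

Write $C\cong A\ot Y$. Then $A\cong\underline{\Hom}_C(C,A)\cong Y^*$, so $\FP C=(\FP A)^2$. Hence both maps in $A\ot A^{\rm op}\twoheadrightarrow C\hookrightarrow M(A)$ are invertible.
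\end{proof}

\subsection{Splitting}
The element $t$ in the next proof is the analogue of the classical Goldman element.

\begin{lem}\label{split}
An Azumaya algebra $A$ in $\cV_m(K)$ has the same multilinear identities as some $M(X)$ or $Q(X)$ defined over an extension of $K$.
\end{lem}
\begin{proof}
Twist one side of the regular bimodule $A\ot A$ by the flip. The result has the form $(A\ot A)\ot J$, and $J$ is invertible because $\FP J=1$. The object $J$ is multiplicative in $A$. For $\Cl$ it is $\Pi$, spanned by $\varepsilon\ot1-1\ot\varepsilon$. So by (V4) we have $J=\one$ for $A'=A$ or for $A'=A\ot\Cl$.

This gives a unit $t\in\Hom(\one,A'\ot A')$ such that conjugation by $t$ is the flip. Its square is central, so we may rescale to get $t^2=1$. Then $t_{12}t_{23}t_{12}=t_{13}=t_{23}t_{12}t_{23}$. We obtain homomorphisms $\sigma\mapsto t_\sigma$ from $S_r$ to the units of $\Hom(\one,A'^{\ot r})$, and conjugation by $t_\sigma$ is the permutation $\sigma$.

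Define a monoidal category with objects $(Y,r)$, for $Y\in\cV_m$ and $r\geq0$, by
\[
\Hom\big((Y,r),(Y',r)\big)=\Hom(Y,Y'\ot A'^{\ot r}).
\]
There are no non-zero maps between objects with different $r$. Composition uses the multiplication of $A'^{\ot r}$. The tensor product is $(Y\ot Y',r+r')$, and the symmetry is that of $\cV_m$ times $t_\sigma$, for the block permutation $\sigma$. This category is integral because $\cV_m$ is.

Put $X_0=(\one,1)$. The algebra $(A',0)$ acts on $X_0$ through $\id_{A'}$, and the symmetry of $X_0\ot X_0$ is the action of $t$. The algebra $\End(X_0^{\ot N})$ has dimension at most $(\FP A')^N$. So $X_0$ has finite rank, by Lemma \ref{rk}(3).

Apply Theorem \ref{embed} to the full monoidal subcategory generated by $X_0$, $A$, $A^*$ and, for odd $p$, $\Pi$ and $\Cl$. Let $F$ be the resulting functor and put $X=F(X_0)$. Then $\Id(FA)=\Id(A)$, and there is a homomorphism $F(A')\to M(X)$. It is injective because $F(A')$ is Azumaya. If $C$ is its image, the symmetry of $X\ot X$ lies in $C\ot C$. That symmetry is the coevaluation for the trace pairing on $M(X)$, so $C=M(X)$.

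If $A'=A$ we are done. Otherwise $F(A)\ot\Cl\cong M(X)$, and $F(A)$ is the centralizer of $\Cl$. By (V4) the $\Cl$-module $X$ is $\Cl\ot X^+$, where $X^+$ is its component in the subcategory $\cV_n^+$. So the centralizer is $M(X^+)\ot\Cl^{\rm op}\cong Q(X^+)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
(1) Let $A$ be one of the listed algebras. It has finite rank, so it satisfies a standard identity. If $f,g\notin\Id(A)$, their images $Y,Y'\subset A$ are non-zero. As $A$ is simple, $YAY'\neq0$, which means $fzg\notin\Id(A)$.

(2) Let $\Gamma\neq0$ be prime. Let $\cP_0$ be the free monoidal category on a non-unital associative algebra $x$. A basis of $\Hom(x^{\ot a},x^{\ot b})$ is given by the $b$-tuples of non-empty monomials that together use each of $a$ variables once. Morphisms to $x$ are multilinear polynomials.

Let $\mathfrak b$ consist of the morphisms $u$ such that $h\circ(u\ot\id_{x^{\ot c}})\in\Gamma$ for all $c\geq0$ and all multilinear polynomials $h$ of the appropriate degree. It is a tensor ideal containing $\Gamma$.

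We claim that $a_N\in\mathfrak b$ for some $N$; this is Kemer's theorem on Capelli identities \cite{K2}. A monomial with $N$ marked variables arises from one of degree at most $2N+1$ by substituting for the unmarked variables. By Regev's theorem \cite{Re}, the multilinear polynomials of degree $r$ modulo $\Gamma$ span a space of dimension at most $c_0^r$, for a constant $c_0\geq1$. Lemma \ref{rk}(3) with $c=c_0^3$ proves the claim.

If $f_1,\dots,f_r\notin\Gamma$, then $f_1z_1f_2\cdots z_{r-1}f_r\notin\Gamma$, so $f_1\ot\cdots\ot f_r\notin\mathfrak b$. Choose a tensor ideal $\fp\supset\mathfrak b$ that is maximal among those containing no such product. These products are closed under $\ot$, so $\cP_0/\fp$ is integral. The polynomials in $\fp$ are exactly those in $\Gamma$. Theorem \ref{embed} now gives a possibly non-unital algebra $A_0$ in some $\cV_m(K)$ with $\Id(A_0)=\Gamma$.

The unital algebra $A_0\oplus\one$ has finite length. So it has ideals $\fp_1,\dots,\fp_r$ with prime quotients $A_1,\dots,A_r$ and with $\fp_1\cdots\fp_r=0$. Suppose that for each $i$ some $f_i\notin\Gamma$ maps $A_0$ into $\fp_i$. Then $f_1z_1f_2\cdots f_r$ vanishes on $A_0$, which is impossible. So for some $i$ the image of $A_0$ in $A_i$ has ideal $\Gamma$. This image is a non-zero ideal of the simple algebra $A_i$. Hence $\Id(A_i)=\Gamma$, and Lemmas \ref{azumaya} and \ref{split} apply.

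(3) Extension of scalars does not change $\Id(A)$. Conversely, let $A_i\in\cV_m(K_i)$, for $i=1,2$, be Azumaya algebras with the same ideal. Let $\cR$ be the free additive rigid monoidal category on the algebra $x$. Its morphisms between powers of $x$ are combinations of partial traces of morphisms of $\cP_0$. Let $F_i\colon\cR\to\cV_m(K_i)$ send $x$ to $A_i$.

We first show that $F_1$ and $F_2$ have the same kernel. For an Azumaya algebra $A$, induction on $b\geq1$ shows that
\[
A^{\ot b}\to\underline{\Hom}(A^{\ot(b-1)},A),\qquad y_1\ot\cdots\ot y_b\mapsto y_1z_1y_2\cdots z_{b-1}y_b,
\]
is invertible. So $\Id(A_i)$ determines the kernel of $F_i$ on $\cP_0$. In particular $A_1$ and $A_2$ have the same rank $r$. Let $u$ be a morphism of $\cR$ between powers of $x$, and apply \eqref{cut} to each traced strand. Modulo $a_{r+1}$, this turns $a_r^{\ot c}\ot u$ into a morphism of $\cP_0$ for large $c$. As $F_i(a_r)\neq0$, the two kernels agree. We replace $\cR$ by its quotient by this kernel.

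Extend $F_i$ to a cocontinuous monoidal functor $\hat F_i$ from linear presheaves on $\cR$ to $\Ind\cV_m(K_i)$. For $f$ in $\cR$, Lemma \ref{cramer} gives $\rho_f$ with $f\rho_f=0$, and the image of $F_i(\rho_f)$ is $\ker F_i(f)$. So the first derived functor of $\hat F_i$ vanishes on finitely presented presheaves, and $\hat F_i$ is exact.

Moreover, $F_i(f)$ is onto exactly when $\rho_{f^*}=0$, a condition independent of $i$. Hence $\hat F_1$ and $\hat F_2$ kill the same quotients of representable presheaves, and therefore the same presheaves. Let $\cQ$ be the quotient by these. It is a monoidal Grothendieck category with faithful exact monoidal functors to both $\Ind\cV_m(K_i)$. So its unit is simple, and $K_0=\End(\one)$ embeds in $K_1$ and in $K_2$.

Embed $K_1$ and $K_2$ over $K_0$ in an algebraically closed field $K$. The $\hat F_i$ induce $K$-linear monoidal functors $\cQ_K\to\cV_m(K)$, with $\cQ_K$ as in Remark \ref{scalars}. They are right exact, hence exact by duality. They send $x$ to the scalar extensions of $A_1$ and $A_2$. By (V6) they are isomorphic, and so are the two algebras.
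\end{proof}

\end{document}
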